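\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Strongly explicit ultraflat Littlewood polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Polynomials whose coefficients all equal $-1$ or $1$ are named after Littlewood, who asked in 1966 whether such a polynomial with $N$ terms can have modulus comparable to $\sqrt N$ on the whole unit circle. The answer is now known to be positive, but the proofs are existence arguments and have left open the problem of an explicit construction. We give a deterministic algorithm that computes, in time polynomial in $\log N$, any prescribed coefficient of a Littlewood polynomial $f_N$ with $N$ terms satisfying
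\[
\abs{f_N(z)}=(1+o(1))\sqrt N\quad\text{uniformly for $\abs z=1$}.
\]
As far as we know, no construction that is explicit in this sense was available even with $1+o(1)$ replaced by two positive constants. The coefficients are given by a formula involving slightly modified Legendre symbols and a table of size at most $O(\log\log N)$. The main new tool is a way of cutting off a character sum along a ragged boundary, which removes the logarithm usually lost in interpolation from roots of unity.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Littlewood polynomial} of length $N$ is a polynomial
\[
f(z)=\sum_{j=0}^{N-1}a_jz^j\quad\text{with $a_j\in\{-1,1\}$}.
\]
Its mean square on the unit circle equals $N$. A sequence of such polynomials is \emph{flat} if $\abs{f(z)}/\sqrt N$ stays between two positive constants on the unit circle, and \emph{ultraflat} if this ratio tends to $1$ uniformly as $N\to\infty$. The study of these notions goes back to Erd\H{o}s~\cite{Erd} and Littlewood~\cite{Lit}.

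The existence questions have been answered. Balister, Bollob\'as, Morris, Sahasrabudhe, and Tiba~\cite{BBMST} proved that flat Littlewood polynomials exist, and recent preprints of OpenAI~\cite{OA1},~\cite{OA2} establish the existence of ultraflat ones. These results do not provide an example in the way that the Rudin-Shapiro polynomials~\cite{Rud} do for the upper bound alone. In~\cite{BBMST}, for instance, a positive proportion of the coefficients is chosen by a discrepancy argument. Such arguments can be derandomised~\cite{LRR}, but the resulting algorithms treat all coefficients together and need time polynomial in $N$. Following the usage in combinatorics, we call a sequence of polynomials \emph{strongly explicit} if $a_j$ can be computed from $N$ and $j$ deterministically in time polynomial in $\log N$.

For complex coefficients of modulus $1$, ultraflat polynomials were shown to exist by Kahane~\cite{Kah}, and the long-standing problem of constructing them effectively was solved by Bombieri and Bourgain~\cite{BB}. For coefficients in $\{-1,1\}$, the known constructions fall well short of flatness. Carroll, Eustice, and Figiel~\cite{CEF} obtained a lower bound of about $N^{0.43}$ from products $f(z)f(z^n)f(z^{n^2})\cdots$, and products of short flat polynomials give $\abs{f(z)}=N^{1/2+o(1)}$. Polynomials whose coefficients are characters of finite fields have modulus close to $\sqrt N$ at nearly all $N$-th roots of unity, but not in between. Their $L^{2q}$ norms are too large for ultraflatness~\cite{HJ},~\cite{GS}, the best asymptotic merit factor obtained from them in~\cite{JKS} is $6.342061\ldots$, and Montgomery~\cite{Mon} proved that the Fekete polynomial for a prime $p$ takes values of order at least $\sqrt p\,\log\log p$.

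In this paper we construct strongly explicit ultraflat Littlewood polynomials of every length (see Theorem~\ref{thm:main}). We know of no earlier strongly explicit sequence that is even flat. The proof does not assume the results of~\cite{BBMST},~\cite{OA1}, or~\cite{OA2}.

The obstacle behind Montgomery's theorem is the following. When a periodic sequence is cut off sharply, its Fourier coefficient at distance $m$ from a given frequency contributes with weight $1/m$, and these weights are not summable. A smooth cutoff would help, but it is incompatible with coefficients in $\{-1,1\}$. We use instead a product of many Legendre symbols and let the position of the cutoff depend on some of these same symbols. This multiplies most of the weights by a lacunary product of cosines, and their sum becomes bounded.

\section{Results}

Our main result reads as follows.

\begin{theorem}
\label{thm:main}
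There is a deterministic algorithm that, given integers $N$ and $j$ with $0\le j<N$, computes a number $a_N(j)\in\{-1,1\}$ in time polynomial in $\log N$, such that the polynomials $f_N(z)=\sum_{j=0}^{N-1}a_N(j)z^j$ satisfy
\[
\lim_{N\to\infty}\;\max_{\abs z=1}\;\bigg|\frac{\abs{f_N(z)}}{\sqrt N}-1\bigg|=0.
\]
\end{theorem}

The merit factor of $f_N$ is $N^2/(\norm{f_N}_4^4-N^2)$, where the norm is taken on the unit circle. The singular values of the circulant matrix formed from the coefficients of $f_N$ are the values of $\abs{f_N}$ at the $N$-th roots of unity. Hence we obtain the following.

\begin{corollary}
There are strongly explicit binary sequences of every length whose merit factor tends to infinity, and strongly explicit circulant matrices of every order with entries in $\{-1,1\}$ whose condition number tends to $1$.
\end{corollary}

We now describe the construction. Write $e(x)=\exp(2\pi ix)$. The accuracy is governed by a finite object that does not depend on $N$. For a positive integer $k$, a \emph{$k$-seed} consists of a prime $n\equiv5\pmod{24}$, a positive integer $K$, and numbers $u_0,\dots,u_{M-1}$ in $[-1,1]\cap2^{1-K}\Z$ such that, with
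\[
U(x)=\frac1{\sqrt{nM}}\sum_{t=0}^{M-1}u_t\,e(tx),
\]
the following conditions hold.
\begin{enumerate}[(i)]
\item We have $M\ge2^k$ and $Kn^{-1/17}\le2^{-k}$, and the interval $(n,2n)$ contains at least $K$ primes congruent to $5$ modulo $24$.
\item We have $\sum_tu_t^2\ge(1-2^{-k})M$.
\item For all real $x$ and all $\sigma_0,\dots,\sigma_{n-1}\in\{-1,1\}$,
\[
1-2^{-k}\le\bigg|\sum_{m=0}^{n-1}\sigma_mU(x-m/n)\bigg|\le1+2^{-k}.
\]
\item For all real $x$,
\[
\sum_{m=0}^{n-1}\abs{U(x-m/n)\,\sin\pi(x-m/n)}\le2^{-k}.
\]
\end{enumerate}

\begin{theorem}
\label{thm:seed}
For every positive integer $k$, there exists a $k$-seed.
\end{theorem}

Fix a $k$-seed, let $P_1,\dots,P_K$ be the first $K$ primes in~(i), and let $P$ be their product. Lemma~\ref{lem:table} attaches to the seed a \emph{table}
\[
F:\Z/P\Z\times\{0,\dots,M-1\}\to\{-1,1\},
\]
which is computable from the seed alone.

For a prime $p\equiv5\pmod8$, we modify the Legendre symbol by putting
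\[
s_p(j)=\begin{cases}
1&\text{if $j\equiv\pm2x^4\pmod p$ for an integer $x$ with $0\le x\le\sqrt p/4$,}\\
(j\mid p)&\text{otherwise.}
\end{cases}
\]
For a product $q$ of distinct such primes, put $s_q=\prod_{p\mid q}s_p$. Let $R(j)$ be the Rudin-Shapiro sequence, which equals $-1$ if the block $11$ occurs an odd number of times in the binary expansion of $j$, and $1$ otherwise.

Given $N$, write $\Lambda=\lceil\log_2N\rceil$ and $\nu=7\lceil\log_2\Lambda\rceil$, and assume that
\begin{equation}
nMP\le\log_2\Lambda.\label{eqn:small}
\end{equation}
For $k\le l\le\nu$, let $p_l$ be the least prime greater than $2^l$ that is congruent to $13$ modulo $24$. Put
\[
L=P\,p_k\cdots p_\nu\,Q'\quad\text{and}\quad Q=nL,
\]
where $Q'$ is a product of distinct primes in $(\Lambda^{20},\Lambda^{80}]$, each congruent to $5$ modulo $8$, chosen such that
\begin{equation}
(1-2^{-k})N\le(M+1)L\le N.\label{eqn:length}
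\end{equation}
We cut the integers into blocks of length $L$ with ragged boundaries, by defining
\[
H_l=\lfloor2^{-l^3}L\rfloor,\qquad H(j)=\sum_{l=k}^\nu H_l\,\frac{1-s_{p_l}(j)}2,\qquad t(j)=\bigg\lfloor\frac{j-H(j)}L\bigg\rfloor.
\]
For $0\le j<N$, the coefficients are
\begin{equation}
a_j=\begin{cases}
s_Q(j)\,F(j,t(j))&\text{if $0\le t(j)<M$,}\\
R(j)&\text{otherwise.}
\end{cases}\label{eqn:coefficients}
\end{equation}

\begin{theorem}
\label{thm:lift}
There are absolute constants $k_0$, $N_0$, and $C$ with the following property. Let $k\ge k_0$ and $N\ge N_0$, and take a $k$-seed satisfying~\eqref{eqn:small}. Then a suitable $Q'$ can be found, together with its prime factors, in time polynomial in $\log N$, and the coefficients~\eqref{eqn:coefficients} satisfy
\[
\Bigg|\,\bigg|\sum_{j=0}^{N-1}a_jz^j\bigg|-\sqrt N\,\Bigg|\le C\,2^{-k/17}\sqrt N\quad\text{for $\abs z=1$}.
\]
\end{theorem}

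Theorem~\ref{thm:main} follows from Theorems~\ref{thm:seed} and~\ref{thm:lift}. Indeed, conditions~(iii) and~(iv) are first-order statements about the real numbers $\cos\pi x$ and $\sin\pi x$ with algebraic coefficients, so they are decidable by Tarski's theorem. Thus a single program can find, by exhaustive search, a $k$-seed and its table for $k=k_0,k_0+1,\dots$ in turn. Run this program for $\Lambda$ steps and take the last completed seed that satisfies~\eqref{eqn:small}. If there is none, or if $N<N_0$, output $1$. Otherwise output~\eqref{eqn:coefficients}. This takes time polynomial in $\Lambda$, because $Q$ has at most $\Lambda$ prime factors and each is at most $\Lambda^{80}$. The value of $k$ that is used tends to infinity with $N$, as required.

For any fixed accuracy, and in particular for flatness, no search is needed, since one fixed table serves for all large $N$. We obtain no useful bound for the size of a seed. Hence we claim no rate of convergence in Theorem~\ref{thm:main}, and the construction is not meant to be practical.

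Section~\ref{sec:tools} contains the estimates for ragged boundaries. Theorem~\ref{thm:lift} is proved in Section~\ref{sec:lift} and Theorem~\ref{thm:seed} in Section~\ref{sec:seed}.

\section{Interpolation from roots of unity}
\label{sec:tools}

In this section and the next, we work in the setting of Theorem~\ref{thm:lift}. We take $k$ and $N$ sufficiently large, and all implied constants are absolute.

We first dispose of the choice of $Q'$. Start with $N/((M+1)Pp_k\cdots p_\nu)$, which is $N^{1-o(1)}$. Divide it by the consecutive primes above $\Lambda^{20}$ that are congruent to $5$ modulo $8$, for as long as the quotient exceeds $\Lambda^{80}$. At most $\Lambda$ primes are used and each is less than $2\Lambda^{20}$, so the final quotient $X$ exceeds $\Lambda^{40}$. As the last factor of $Q'$, take the largest prime up to $X$ in the same residue class. Since $2^k\le\log_2\Lambda$, the prime number theorem for arithmetic progressions, with its classical error term, shows that this prime exceeds $(1-2^{-k})X$. This gives~\eqref{eqn:length}.

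We have $2^l<p_l<2^{l+1}$. Hence $Q$ is a product of distinct primes congruent to $5$ modulo $8$, and
\begin{equation}
p_k\cdots p_l\le2^{l^2},\qquad\sum_{p\mid Q}p^{-1/17}\ll2^{-k/17}.\label{eqn:primes}
\end{equation}
Moreover $\nu\ge2k$, $L\ge2^{\nu^3}$, and $0\le H(j)<L$.

The modification of the Legendre symbol supplies the Fourier coefficient at zero, which the Legendre symbol lacks.

\begin{lemma}
\label{lem:gauss}
Let $p\equiv5\pmod8$ be prime. For every integer $m$, the number
\[
\widehat s_p(m)=\frac1{\sqrt p}\sum_{y\bmod p}s_p(y)\,e(my/p)
\]
is real and has modulus $1+O(p^{-1/17})$.
\end{lemma}

\begin{proof}
Modulo $p$, the number $2$ is a nonsquare and $-1$ is a square but not a fourth power. Put $X=\lfloor\sqrt p/4\rfloor$. If $1\le x<y\le X$, then $p$ does not divide $(y^2-x^2)(y^2+x^2)$. Hence the residues $\pm2x^4$ with $1\le x\le X$ are $2X$ distinct nonsquares. The evaluation of the quadratic Gauss sum gives
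\[
\sqrt p\;\widehat s_p(m)=\sqrt p\,(m\mid p)+1+4\re\sum_{x=1}^Xe(2mx^4/p).
\]
If $p\mid m$, this is $\sqrt p+O(1)$. Otherwise Weyl's inequality~\cite[Lemma~2.4]{Vau} bounds the last sum by $O_\epsilon(X^{1+\epsilon}(p^{-1}+X^{-1}+pX^{-4})^{1/8})$ for every $\epsilon>0$, and hence by $O(p^{1/2-1/17})$.
\end{proof}

Next we expand a sum over ragged blocks in the Fourier coefficients of its periodic part. For ordinary intervals, expansions of this kind underlie~\cite{Mon},~\cite{HJ}, and~\cite[Proposition~3.1]{GS}. Put $D(\xi)=\sum_{j=0}^{L-1}e(j\xi)$ and write $I[E]$ for the indicator of a condition $E$.

\begin{proposition}
\label{pro:interpolation}
Let $q=Gq_0$ be a divisor of $Q$ with $p_k\cdots p_\nu\mid q_0$, and let $g(j,t)$ have period $G$ in $j$. For real $\theta$, put $\xi_m=\theta-m/q$. Then
\begin{multline*}
\sum_{j\,:\,0\le t(j)<M}s_{q_0}(j)\,g(j,t(j))\,e(j\theta)\\
=\frac1{\sqrt{qG}}\sum_{m\,:\,-1/2<\xi_m\le1/2}\kappa(m)D(\xi_m)\sum_{y\bmod G}\;\sum_{t=0}^{M-1}g(y,t)\,e\Big(\frac{m_Gy}G+tL\xi_m\Big),
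\end{multline*}
where $m_G$ is an integer depending on $m$, and
\begin{equation}
\abs{\kappa(m)}\ll\prod_{l=k}^\nu\Big(\abs{\cos\pi H_l\xi_m}+\sqrt{p_l}\,\abs{\sin\pi H_l\xi_m}\,I[p_l\mid m]\Big).\label{eqn:kappa_far}
\end{equation}
If $L\abs{\xi_m}\le1/2$, then also
\begin{equation}
\kappa(m)=\pm1+O(2^{-k/17}+L\abs{\xi_m}).\label{eqn:kappa_near}
\end{equation}
\end{proposition}

\begin{proof}
For $j\equiv y\pmod q$, we have $t(j)=t$ exactly when $0\le j-H(y)-tL<L$. Detect the congruence by $q^{-1}\sum_me(m(y-j)/q)$ and sum over $j$. The left hand side becomes
\[
\frac1q\sum_mD(\xi_m)\sum_{y\bmod q}\;\sum_{t=0}^{M-1}s_{q_0}(y)\,g(y,t)\,e\Big(\frac{my}q+H(y)\xi_m+tL\xi_m\Big).
\]
For $d\mid q$, define $m_d$ by $m_d\,q/d\equiv m\pmod d$. By the Chinese remainder theorem, the sum over $y$ factors. This gives the stated identity with $\kappa(m)=\prod_{p\mid q_0}\kappa_p$, where $\kappa_p=\widehat s_p(m_p)$ unless $p$ is one of the $p_l$. For $s\in\{-1,1\}$, we have
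\[
s\,e\Big(x\,\frac{1-s}2\Big)=\frac{1+e(x)}2\,s+\frac{1-e(x)}2,
\]
and therefore
\[
\kappa_{p_l}=\frac{1+e(H_l\xi_m)}2\,\widehat s_{p_l}(m_{p_l})+\frac{1-e(H_l\xi_m)}2\,\sqrt{p_l}\;I[p_l\mid m].
\]
In particular $\kappa_{p_l}=\widehat s_{p_l}(m_{p_l})+O(2^{l/2-l^3}L\abs{\xi_m})$. Both estimates now follow from Lemma~\ref{lem:gauss} and~\eqref{eqn:primes}.
\end{proof}

The following lemma is the key to the construction. Without the weight $W(m)$, the sum would have order $\log N$.

\begin{lemma}
\label{lem:kernel}
Let $x$ be real. For $k\le l\le\nu$, let $2^{-l^3-1}\le\alpha_l\le2^{-l^3+1}$ and let $C_l$ be a residue class modulo $p_l$. Put
\[
W(m)=\prod_{l=k}^\nu\Big(\abs{\cos\pi\alpha_l(x-m)}+\sqrt{p_l}\,\abs{\sin\pi\alpha_l(x-m)}\,I[m\in C_l]\Big).
\]
Then
\[
\sum_{m\,:\,\abs{x-m}\le N}\frac{W(m)}{1+\abs{x-m}}\ll k^3.
\]
\end{lemma}

\begin{proof}
For $X\in\{1,2,4,\dots,2^\Lambda\}$, let $S(X)$ be the sum of $W(m)$ over $\abs{x-m}\le X$. It suffices to show that $\sum_XS(X)/X\ll k^3$. Fix $X$ and let $d$ be the largest integer with $2^{d^3}\le X$.

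For $\abs{x-m}\le X$ and $l\ge d+2$, the $l$-th factor of $W(m)$ is at most $1+O(2^{l/2-l^3+(l-1)^3})$. The product of these factors is bounded, so that $W(m)\ll B(m)$, where
\[
B(m)=\prod_{k\le l\le\min(d+1,\nu)}\big(1+20\sqrt{p_l}\;I[m\in C_l]\big).
\]
The function $B$ is periodic with mean $\prod(1+20/\sqrt{p_l})=O(1)$. Either it is constant or its period is at most $2^{(d+1)^2}\le X$. Hence $S(X)\ll X$.

Now suppose that $d>2k$, and put $r=\min(d-1,\nu)$ and $l_0=\lfloor r/2\rfloor$, so that $l_0\ge k$. For $l_0\le l\le r$, define $Y_l=2^{l^3+5}$ and
\[
W_l(m)=B(m)\prod_{l_0<h\le l}\Big(\abs{\cos\pi\alpha_h(x-m)}+\frac1{20}\Big).
\]
Since $a+b\le(a+\frac1{20})(1+20b)$ for $a,b\ge0$, we have $W(m)\ll W_r(m)$ for $\abs{x-m}\le X$. We claim that, for an absolute constant $c$ and every set $J$ of at least $Y_l$ consecutive integers,
\begin{equation}
\sum_{m\in J}W_l(m)\le c\,(4/5)^{l-l_0}\abs J.\label{eqn:induction}
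\end{equation}
This holds for $l=l_0$, because the period of $B$ is at most $2^{(r+2)^2}\le Y_{l_0}$. For $l>l_0$, split $J$ into intervals with between $Y_{l-1}$ and $2Y_{l-1}$ elements. On each of them, $\abs{\cos\pi\alpha_l(x-m)}$ varies by at most $2\pi\alpha_lY_{l-1}\le1/20$. Applying the inductive hypothesis to each interval gives
\[
\sum_{m\in J}W_l(m)\le c\,(4/5)^{l-1-l_0}\sum_{m\in J}\Big(\abs{\cos\pi\alpha_l(x-m)}+\frac1{10}\Big).
\]
Since $\alpha_l\abs J\ge16$, the mean of $\abs{\cos\pi\alpha_l(x-m)}$ over $J$ is at most $\frac{17}{16}\cdot\frac2\pi+\pi\alpha_l$, which is less than $\frac7{10}$. This proves~\eqref{eqn:induction}.

As $Y_r\le X$, we conclude that $S(X)\ll(4/5)^{r/2}X\le0.9^rX$. Each value of $d$ arises from $O(1+d^2)$ values of $X$. Therefore
\[
\sum_X\frac{S(X)}X\ll k^3+\sum_{d>2k}d^2\,0.9^d+\Lambda\,0.9^\nu\ll k^3,
\]
where we used $0.9^7<1/2$.
\end{proof}

\section{From seeds to Littlewood polynomials}
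\label{sec:lift}

This section contains the proof of Theorem~\ref{thm:lift}. We obtain the table by rounding the seed one binary digit at a time, as in Lov\'asz, Spencer, and Vesztergombi~\cite{LSV}. The additional feature is that the $i$-th rounding error carries the factor $s_{P_i}$, which cancels against the same factor of $s_Q$ and so shortens the period. Write $G_i=P_1\cdots P_{i-1}$, with $G_1=1$.

\begin{lemma}
\label{lem:table}
There are functions $\rho_i:\Z/G_i\Z\times\{0,\dots,M-1\}\to\{-1,0,1\}$, computable from the seed, such that
\[
F(y,t)=u_t+\sum_{i=1}^K2^{i-K}s_{G_{i+1}}(y)\,\rho_i(y,t)
\]
takes only the values $-1$ and $1$, and such that, for all integers $m$ and real~$x$,
\begin{equation}
\bigg|\sum_{y\bmod G_i}\;\sum_{t=0}^{M-1}\rho_i(y,t)\,e\Big(\frac{my}{G_i}+tx\Big)\bigg|\ll2^{(K-i-k)/3}\sqrt{G_iM}.\label{eqn:rho}
\end{equation}
\end{lemma}

We use Spencer's theorem~\cite{Spe}: given $Z$ linear forms in $A\le Z$ variables with coefficients in $[-1,1]$, the variables can be given values in $\{-1,1\}$ such that every form is $O(\sqrt{A\log(2Z/A)})$. This bound is $O((A/Z)^{1/3}\sqrt Z)$.

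\begin{proof}[Proof of Lemma~\ref{lem:table}]
Put $F_0(y,t)=u_t$. Suppose that $F_{i-1}$ has period $G_i$ in $y$ and takes values in $[-1,1]\cap(1+2^{i-K}\Z)$. Let $A_i$ be the set of pairs $(y\bmod G_i,t)$ at which $F_{i-1}\notin1+2^{i+1-K}\Z$. On $A_i$ we have $\abs{F_{i-1}}\le1-2^{i-K}$. Let $\rho_i$ be $\pm1$ on $A_i$ and zero elsewhere, and put
\[
F_i=F_{i-1}+2^{i-K}s_{G_{i+1}}\rho_i.
\]
For any choice of the signs, $F_i$ takes values in $[-1,1]\cap(1+2^{i+1-K}\Z)$. In particular $F=F_K$ takes values in $\{-1,1\}$.

By Lemma~\ref{lem:gauss} and~(i), the mean of $s_{P_i}$ is $O(2^{-k})$. Averaging first over $y$ modulo $P_i$, we see that the mean of $F_i^2$ is at least the mean of $F_{i-1}^2$ minus $O(2^{i-K-k})$. By~(ii), the mean of $1-F_i^2$ is therefore $O(2^{-k})$ for every $i$. Since $1-F_{i-1}^2\ge2^{i-K}$ on $A_i$, this gives $\abs{A_i}\ll2^{K-i-k}G_iM$.

Choose $\rho_i$ to be the lexicographically first function that minimises the maximum of the left hand side of~\eqref{eqn:rho} over all $m$ and all $x\in\frac1{16M}\Z$. Spencer's theorem with $Z=32G_iM$, applied to real and imaginary parts, gives~\eqref{eqn:rho} for these $x$. By Bernstein's inequality, the maximum over all real $x$ is at most twice as large.
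\end{proof}

Fix a real number $\theta$. By~\eqref{eqn:length}, every integer $j$ with $0\le t(j)<M$ lies in $[0,N)$. Hence
\[
\sum_{j=0}^{N-1}a_je(j\theta)=S_0+\sum_{i=1}^K2^{i-K}S_i+S_R,
\]
where $S_R$ is the contribution of the second case of~\eqref{eqn:coefficients} and
\[
S_0=\sum_js_Q(j)\,u_{t(j)}\,e(j\theta),\qquad S_i=\sum_js_{Q/G_{i+1}}(j)\,\rho_i(j,t(j))\,e(j\theta),
\]
both sums being over $0\le t(j)<M$. We treat the three kinds of terms in turn.

\begin{lemma}
\label{lem:main_term}
We have $\abs{S_0}=(1+O(2^{-k/17}))\sqrt{ML}$.
\end{lemma}

\begin{proof}
Proposition~\ref{pro:interpolation} with $G=1$ and $q=Q=nL$ gives
\[
\frac{S_0}{\sqrt{ML}}=\sum_m\kappa(m)\,\frac{D(\xi_m)}L\,U(L\xi_m),
\]
where $L\xi_m=L\theta-m/n$. Each residue class modulo $n$ contains exactly one $m^*$ for which $x=L\xi_{m^*}$ lies in $(-1/2,1/2]$. For the other members $m=m^*+nm'$ of this class, we have $L\xi_m=x-m'$, so that
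\[
U(L\xi_m)=U(x)\quad\text{and}\quad\frac{\abs{D(\xi_m)}}L\le\frac{\abs{\sin\pi x}}{2\abs{x-m'}}.
\]
The condition $p_l\mid m$ confines $m'$ to one residue class modulo $p_l$. By~\eqref{eqn:kappa_far} and Lemma~\ref{lem:kernel} with $\alpha_l=H_l/L$, the terms with $m'\ne0$ contribute $O(k^3\abs{U(x)\sin\pi x})$. By~\eqref{eqn:kappa_near} and $D(x/L)/L=1+O(\abs x)$, the term $m=m^*$ equals
\[
\pm U(x)+O\big(2^{-k/17}\abs{U(x)}+\abs{U(x)\sin\pi x}\big).
\]
Now sum over the $n$ classes. By~(iii), the sum of the terms $\pm U(x)$ has modulus $1+O(2^{-k})$. Applying~(iii) with the signs of the real parts and then of the imaginary parts shows that the sum of the $\abs{U(x)}$ is at most $4$. By~(iv), the remaining errors add up to $O(k^32^{-k})$.
\end{proof}

\begin{lemma}
\label{lem:rounding_terms}
We have $\sum_{i=1}^K2^{i-K}\abs{S_i}\ll k^32^{-k/3}\sqrt{ML}$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{pro:interpolation} with $G=G_i$ and $q_0=Q/G_{i+1}$. Then $q=nL/P_i$ lies between $L/2$ and $L$, so that $\abs{D(\xi_m)}\ll L/(1+\abs{q\theta-m})$. From~\eqref{eqn:kappa_far},~\eqref{eqn:rho}, and Lemma~\ref{lem:kernel} with $x=q\theta$ and $\alpha_l=H_l/q$, we obtain
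\[
\abs{S_i}\ll k^3\,2^{(K-i-k)/3}\sqrt{ML}.
\]
Multiply by $2^{i-K}$ and sum over $i$.
\end{proof}

\begin{lemma}
\label{lem:ends}
We have $\abs{S_R}\ll2^{-k/2}\sqrt N$.
\end{lemma}

\begin{proof}
For every set $J$ of consecutive nonnegative integers, we have
\begin{equation}
\bigg|\sum_{j\in J}R(j)e(j\theta)\bigg|\ll\sqrt{\abs J}\label{eqn:RS}
\end{equation}
uniformly in $\theta$. Indeed, $J$ is a union of dyadic intervals, at most two of each length, and on each of them the sum has the modulus of a Rudin-Shapiro polynomial~\cite{Rud}. Averaging over translates of $\theta$ shows that~\eqref{eqn:RS} remains true if $j$ is restricted to a residue class.

Let $\Sigma(x)$ be the sum of $R(j)e(j\theta)$ over all $j$ with $0\le j-x<H(j)$. Then
\[
S_R=\Sigma(0)-\Sigma(ML)+\sum_{ML\le j<N}R(j)e(j\theta).
\]
The condition $0\le j-x<H(j)$ holds if and only if there is an $l$, necessarily unique, such that $s_{p_l}(j)=-1$ and
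\[
0\le j-x-\sum_{h=k}^{l-1}H_h\,\frac{1-s_{p_h}(j)}2<H_l.
\]
Once $l$ and the class of $j$ modulo $p_k\cdots p_l$ are fixed, this describes an interval of length $H_l$. By~\eqref{eqn:primes} and~\eqref{eqn:RS},
\[
\abs{\Sigma(x)}\ll\sum_l2^{l^2}\sqrt{H_l}\ll\sqrt L\quad\text{for $x\in\{0,ML\}$}.
\]
Finally, $L\le2^{-k}N$ and $N-ML\le2^{1-k}N$ by~(i) and~\eqref{eqn:length}.
\end{proof}

Since $ML=(1+O(2^{-k}))N$, Lemmas~\ref{lem:main_term},~\ref{lem:rounding_terms}, and~\ref{lem:ends} together prove Theorem~\ref{thm:lift}.

\section{Existence of seeds}
\label{sec:seed}

It remains to prove Theorem~\ref{thm:seed}. Apart from the definition of a seed, the notation in this section is independent of the previous ones. We write $\widehat v(\xi)=\int v(t)e(-t\xi)\,dt$. Seeds will be obtained by sampling the following function.

\begin{proposition}
\label{pro:function}
For $0<\delta<1/10$, there are a positive integer $Z$ and a smooth function $v:\R\to[-1,1]$, vanishing outside $(0,Z)$, such that
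\[
\bigg|\sum_{m\in\Z}\sigma_m\widehat v(\xi-m)\bigg|=(1+O(\delta))\sqrt Z
\]
for all real $\xi$ and all signs $\sigma_m\in\{-1,1\}$, with an absolute implied constant.
\end{proposition}

We shall evaluate an auxiliary polynomial on a torus along curves, and arrange the resulting frequency intervals by a hypergraph matching. As we understand it, this is the strategy of~\cite{OA1},~\cite{OA2}, and we claim no novelty for Lemmas~\ref{lem:torus} and~\ref{lem:packing}. The use of stationary phase is as in~\cite{Kah}. We give full proofs, since we need a conclusion that holds for all signs $\sigma_m$.

Let $0<\gamma<1/6$ and $0<\eta<1$. Choose a smooth function $w:[0,1]\to[\eta,1]$ that equals $1$ on $[3\gamma,1-3\gamma]$ and $\eta$ outside $(2\gamma,1-2\gamma)$. Choose a smooth function $\omega$ that equals $1$ on $[2\gamma,1-2\gamma]$, vanishes outside $(\gamma,1-\gamma)$, and is monotone on the two remaining intervals. Put $\Omega=\omega w$, extended by zero, and let $\phi$ satisfy $\phi''=w^2$ and $\phi'(1/2)=0$. Then $\phi'([0,1])$ is a subinterval of $[-1/2,1/2]$ of length at least $1-6\gamma$.

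For real $a\ne0$, put $J_a=a\phi'([0,1])$, let $\tau_a:J_a\to[0,1]$ be the inverse of $a\phi'$, and put $\psi_a(\xi)=\xi\tau_a(\xi)-a\phi(\tau_a(\xi))$, so that $\psi_a'=\tau_a$. The method of stationary phase~\cite[Theorems~7.7.1 and~7.7.5]{Hor} gives, as $T\to\infty$ with all else fixed and uniformly for real $\xi$,
\begin{multline}
\sqrt{T\abs a}\int_0^1\Omega(y)\,e(Ta\phi(y)-T\xi y)\,dy\\
=\omega(\tau_a(\xi))\,e\Big(\frac{\sgn a}8-T\psi_a(\xi)\Big)+O\Big(\frac1{T(1+\xi^2)}\Big),\label{eqn:stationary}
\end{multline}
where the main term is read as zero for $\xi\notin J_a$.

We also use van der Corput's estimates~\cite[Lemma~4.4 and Theorem~5.9]{Tit} for a real quadratic polynomial $h$ with $\abs{h''}=\mu>0$. The integral of $e(h)$ over any interval is $O(\mu^{-1/2})$, and its sum over $X$ consecutive integers is $O(X\mu^{1/2}+\mu^{-1/2})$. By partial integration and summation, these bounds persist in the presence of a weight whose supremum and total variation are $O(1)$.

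\begin{lemma}
\label{lem:torus}
For $0<\delta<1/10$, there are a positive integer $d$, a finite set $S$ of pairwise linearly independent vectors in $\Z^d$, a vector $\lambda\in\R^d$, and a trigonometric polynomial
\[
\Phi(x)=2\re\sum_{m\in S}c_m\,e(m\cdot x)
\]
such that $\abs\Phi\le1$, $\abs{c_m}^2=\lambda\cdot m>0$ for all $m\in S$, and $1-\delta<2\sum_m\abs{c_m}^2<1$.
\end{lemma}

\begin{proof}
Put $\Psi_0=0$ and $\Psi_{i}=\Psi_{i-1}+\frac12(1-\Psi_{i-1}^2)\cos2\pi x_i$. Then $\abs{\Psi_i}\le1$ and
\[
\norm{\Psi_i}_2^2\ge\norm{\Psi_{i-1}}_2^2+\tfrac18\big(1-\norm{\Psi_{i-1}}_2^2\big)^2.
\]
Hence some $\Psi=\Psi_i$ has $\norm\Psi_2^2>1-\delta$. Each of its frequencies has last nonzero coordinate $\pm1$, so two of them are parallel only if they agree up to sign. Choose $\lambda_0$ orthogonal to none of them. We can then write $\Psi(x)=2\re\sum_{i=1}^rb_i\,e(m_i\cdot x)$, where $b_i\ne0$, $\lambda_0\cdot m_i>0$, and the $m_i$ are pairwise linearly independent.

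We next find real vectors $\ell_1,\dots,\ell_r$ and $\beta>0$ such that
\begin{equation}
\prod_{j=1}^r\abs{\ell_j\cdot m_i}=\beta\,\frac{\abs{b_i}^2}{\lambda_0\cdot m_i}\quad\text{for all $i$}.\label{eqn:forms}
\end{equation}
Let $g_j$ be orthogonal to $m_j$ and to no other $m_i$, and try $\ell_j=g_j+\beta t_jm_j$ with $t_j>0$. The equations become
\[
t_i\,(m_i\cdot m_i)\prod_{j\ne i}\abs{(g_j+\beta t_jm_j)\cdot m_i}=\frac{\abs{b_i}^2}{\lambda_0\cdot m_i}.
\]
For $\beta=0$, they have a positive solution, at which the Jacobian in $t_1,\dots,t_r$ is diagonal and invertible. The implicit function theorem gives a positive solution for small $\beta>0$.

For $a\ne0$, define
\[
E_a(y)=\frac1{\sqrt{T\abs a}}\sum_{h\in\Z\cap TJ_a}e\Big(\frac{\sgn a}8-T\psi_a(h/T)+hy\Big).
\]
If we insert the weight $\omega(\tau_a(h/T))$, then by~\eqref{eqn:stationary} we obtain the Fourier series of $\Omega(y)e(Ta\phi(y))$ on $[0,1]$, up to a uniform error $O(T^{-1/2})$. The complementary weight is supported on two ranges of at most $T\abs a\eta^2+1$ integers each. On each range it is monotone and the phase is quadratic, with second derivative of modulus $(T\abs a\eta^2)^{-1}$. By van der Corput's estimate,
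\[
E_a(y)=\Omega(y)\,e(Ta\phi(y))+O(\eta)\quad\text{for $0\le y\le1$ and large $T$},
\]
with an absolute implied constant. Consequently
\[
\Phi_0(x,y)=2\re\sum_{i=1}^rb_i\,e(m_i\cdot x)\prod_{j=1}^rE_{\ell_j\cdot m_i}(y_j)
\]
differs, for $y\in[0,1]^r$, by $O_\Psi(\eta)$ from
\[
\Omega(y_1)\cdots\Omega(y_r)\;\Psi\Big(x+T\sum_j\phi(y_j)\ell_j\Big).
\]
The latter function is bounded by $1$ and has mean square at least $(1-6\gamma)^r\norm\Psi_2^2$. Take $\gamma$ and $\eta$ small, take $T$ large, and let $\Phi$ be $\Phi_0$ divided by a suitable number slightly greater than $1$. Then $\abs\Phi<1$ and $\norm\Phi_2^2>1-\delta$.

The frequencies $(m_i,h_1,\dots,h_r)$ in the definition of $\Phi_0$ are pairwise linearly independent. By~\eqref{eqn:forms}, the coefficient at such a frequency has squared modulus $\lambda_0\cdot m_i/(\beta T^r)$. So we can take $\lambda$ to be a multiple of $(\lambda_0,0,\dots,0)$.
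\end{proof}

\begin{lemma}
\label{lem:packing}
Let $m_1,\dots,m_r\in\Z^d$ be pairwise linearly independent, where $r\ge2$, and let $z_1,\dots,z_r$ be positive with $2\sum_iz_i<1$. For arbitrarily large $B$, there are $\alpha_1,\dots,\alpha_B\in\R^d$ such that the $2rB$ closed arcs in $\R/\Z$ with centres $\pm m_i\cdot\alpha_b$ and lengths $z_i/B$ are pairwise disjoint.
\end{lemma}

We use the Frankl-R\"odl-Pippenger theorem in the following form, due to Kahn~\cite{Kahn}. For every $r$ and $\epsilon>0$, there is an $\epsilon'>0$ with this property. Suppose that the edges of an $r$-uniform hypergraph carry nonnegative weights, that the edges through any vertex have total weight at most $1$, and that the edges through any two distinct vertices have total weight at most $\epsilon'$. Then there is a matching whose size is at least $1-\epsilon$ times the total weight of all edges.

\begin{proof}[Proof of Lemma~\ref{lem:packing}]
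Fix $\kappa>1$ with $2\kappa\sum_iz_i<1$. Choose a small $\epsilon>0$ and a large integer $h$ such that $(1-\epsilon)^2-2r/h>1/\kappa$ and such that, for some integers $o_1,\dots,o_r$, the intervals $[o_i-\kappa hz_i,o_i+\kappa hz_i]$ are disjoint and lie in $(0,h)$. Let $\ell$ be a large prime. In this proof, implied constants may depend on everything except $\ell$.

Divide the integers in $[0,\ell/2)$ into consecutive blocks of length $h^2$, the last of which may be shorter. Give each block an independent uniformly random shift in $\Z/h\Z$, and let the \emph{label} of $x$ be $x$ plus the shift of its block, modulo~$h$. The vertices of our hypergraph are the integers whose label is one of the~$o_i$.

For $\alpha\in(\Z/\ell\Z)^d$, let $x_i(\alpha)\in[0,\ell/2)$ be congruent to $\pm m_i\cdot\alpha$. Call $\alpha$ \emph{good} if the $x_i(\alpha)$ lie in $r$ different blocks. All but $O(\ell^{d-1})$ vectors are good. For every good $\alpha$ such that $x_i(\alpha)$ has label $o_i$ for all $i$, add the weight $(1-\epsilon)h^{r-1}/(2\ell^{d-1})$ to the edge $\{x_1(\alpha),\dots,x_r(\alpha)\}$. The expected total weight is $(1-\epsilon)\ell/(2h)-O(1)$. Prescribing two of the $x_i(\alpha)$ leaves $O(\ell^{d-2})$ choices for $\alpha$, so the weight through two vertices is $O(1/\ell)$.

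Fix $x$ and condition on its label being $o_i$. At most $2\ell^{d-1}$ good vectors have $x_i(\alpha)=x$, and each contributes with probability $h^{1-r}$. Two such contributions are independent unless the vectors share a second block, and each vector does so with $O(\ell^{d-2})$ others. Thus the weight through $x$ has mean at most $1-\epsilon$ and variance $O(1/\ell)$. It exceeds $1$ with probability $O(1/\ell)$ and is always $O(1)$. Deleting all edges through vertices of weight greater than $1$ therefore removes expected weight $O(1)$. By Kahn's theorem, some choice of shifts admits a matching of size $(1-\epsilon)^2\ell/(2h)-O(1)$.

Discard the edges that have a vertex among the first $h$ or the last $h$ integers of a block. There are at most $r\ell/h^2+O(1)$ of them, so $B\ge\ell/(2\kappa h)$ edges remain. Around each remaining vertex with label $o_i$, draw the interval of radius $\kappa hz_i$. By the choice of the $o_i$, these intervals are disjoint and lie in $(0,\ell/2)$. Since $z_i/B\le2\kappa hz_i/\ell$, the lemma follows by taking one vector $\alpha/\ell$ for each remaining edge.
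\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:function}]
Take $\Phi$ from Lemma~\ref{lem:torus} and put $r=\abs S$. We have $r\ge2$, since $\abs\Phi\le1$ and $\norm\Phi_2^2>1/2$. Apply Lemma~\ref{lem:packing} to $S$ and the numbers $\abs{c_m}^2$, with $B\ge1/\delta$. Now let $\omega$, $\Omega$, and $\phi$ be formed with $\gamma=\delta$ and with a new $\eta$, which is small in terms of $\delta$, $r$, and $B$. Finally, let $T$ be a large integer.

\emph{Step 1: A sum of chirps.} By a \emph{chirp} we mean a function
\[
t\mapsto c\;\Omega\Big(\frac{t/T-b}h\Big)\;e\Big(\beta t+Tha\,\phi\Big(\frac{t/T-b}h\Big)\Big),
\]
where $a,h>0$ and $\abs c^2h=Ba$. Its \emph{slot} is $[b,b+h]$ and its \emph{band} is $J=\beta+J_a$. For $\xi\in J$, put $\tau(\xi)=b+h\tau_a(\xi-\beta)$. By~\eqref{eqn:stationary}, the Fourier transform of the chirp is
\begin{equation}
\sqrt{TB}\;\zeta\,\omega(\tau_a(\xi-\beta))\,e(-T\psi(\xi))+O\big(T^{-1/2}(1+\xi^2)^{-1}\big),\label{eqn:chirp}
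\end{equation}
where $\psi'=\tau$, the constant $\zeta$ has modulus $1$, and the main term is zero outside~$J$.

For $m\in S$ and $1\le b\le B$, take the chirp with $c=c_m$, $h=1$, $a=\lambda\cdot m/B$, and $\beta=m\cdot\alpha_b$. Modulo $1$, these bands and their negatives are disjoint and have total length at least $(1-6\delta)(1-\delta)$. In particular they avoid $0$ and $1/2$, and they leave $rB+1$ open gaps in $(0,1/2)$, of total length $O(\delta)$. In each gap, choose a closed interval that omits at most $\eta^2$ at either end, and make it the band of a further chirp with $c=1/2$. The slots of these further chirps have total length $O(\delta B)$, and we place them consecutively from $B+1$ onwards. Then all slots lie in $[1,Y]$ for an integer $Y=(1+O(\delta))B$.

Adding suitable integer vectors to the $\alpha_b$ and integers to the other $\beta$, we may assume that the bands and their negatives are at distance greater than $2$ from each other in $\R$. Let $g_0$ be twice the real part of the sum of all chirps. For $y=t/T\in[b,b+1]$ with $1\le b\le B$, we have
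\[
g_0(t)=\Omega(y-b)\,\Phi\big(t\alpha_b+T\phi(y-b)\lambda/B\big).
\]
Elsewhere at most one chirp is nonzero, and it has $c=1/2$. Hence $\abs{g_0}\le1$.

\emph{Step 2: Joining the bands.} Modulo $1$, the bands and their negatives cover the circle except for open arcs of length at most $2\eta^2$, which we call \emph{joints}. Extend $\tau$ to a continuous even function of period $1$ that vanishes at the midpoint of every joint and is linear on both of its halves. Then $\tau$ is Lipschitz and takes values in $[0,Y]$. Let $\psi$ be an antiderivative of $\tau$ on $\R$, and adjust the constants $\zeta$ in~\eqref{eqn:chirp} accordingly.

For each band $J$, we define a continuous function $A_J$ that equals $\zeta$ on $J$ and vanishes outside the union of $J$ and the two adjacent joints. Traverse either joint, starting from $J$. On the first third, $\abs{A_J}=1$ and the argument changes linearly by at most $2\pi$. On the middle third, the argument is constant and $\abs{A_J}=\cos\vartheta$, where $\vartheta$ increases linearly from $0$ to $\pi/2$. On the last third, $A_J=0$. We choose the two changes of argument such that
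\[
V_J(\xi)=A_J(\xi)\,e(-T\psi(\xi))
\]
has argument $\pi/4$ at the midpoint of the right joint and $-\pi/4$ at the midpoint of the left joint. The function $\overline{V_J(-\xi)}$ has the same description relative to $-J$. Put
\[
V(\xi)=\sum_J\big(V_J(\xi)+\overline{V_J(-\xi)}\big).
\]
The functions in this sum have disjoint supports. If $\xi$ does not lie in the open middle third of a joint modulo $1$, then exactly one of the numbers $V(\xi-m)$ is nonzero, and it has modulus $1$. Otherwise two of them are nonzero, with moduli $\cos\vartheta$ and $\sin\vartheta$. Their arguments differ by $\pi/2$, since this is so at the midpoint and both have derivative $-2\pi T\tau(\xi)$. In either case,
\begin{equation}
\bigg|\sum_m\sigma_mV(\xi-m)\bigg|=1\quad\text{for all signs $\sigma_m$}.\label{eqn:exact}
\end{equation}

\emph{Step 3: The size of the inverse transform.} Let $g$ be the smooth real function with $\widehat g=\sqrt{TB}\,V$. Consider the difference between $\sqrt{TB}\,V_J$ and the main term of~\eqref{eqn:chirp}. It is supported on six intervals: the four halves of the adjacent joints and the two ends of $J$ on which $\omega(\tau_a(\xi-\beta))\ne1$. On each of them, it is $\sqrt{TB}\,e(-T\psi)$ times a weight with supremum and total variation $O(1)$, and $\tau$ is linear with $\abs{\tau'}\ge\eta^{-2}$. Indeed, $\tau'=h/(a\eta^2)=B/(\abs c^2\eta^2)$ on the ends of $J$, while on half a joint $\tau$ changes by at least $1$ over a length of at most $\eta^2$. By van der Corput's estimate, the inverse Fourier transform of this difference is $O(\eta\sqrt B)$, with an absolute implied constant. There are $2rB+1$ chirps, so
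\[
\abs{g-g_0}\le O(\eta rB^{3/2})+o(1)\quad\text{as $T\to\infty$}.
\]
Hence $\abs g\le1+\delta$ if $\eta$ is small and $T$ is large.

\emph{Step 4: Truncation.} Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[0,Y]$, and zero outside $(-1,Y+1)$. The Fourier transform of $g(t)\chi(t/T)$ is
\[
\sqrt{TB}\int V(\xi-z/T)\,\widehat\chi(z)\,dz.
\]
The Lipschitz constants of $\tau$ and the $A_J$ are bounded independently of $T$, so
\[
V(\xi-z/T)=V(\xi)\,e(z\tau(\xi))+O\big((\abs z+z^2)/T\big).
\]
As $\chi(\tau(\xi))=1$, the integral equals $V(\xi)+O(1/T)$. For large $\abs\xi$, the integrand vanishes unless $\abs z\ge T\abs\xi/2$. The error is therefore $O(T^{-1}(1+\xi^2)^{-1})$, which is summable over the integer translates of $\xi$. Put $Z=(Y+2)T$ and
\[
v(t)=\frac{g(t-T)\,\chi(t/T-1)}{1+\delta}.
\]
Since $T$ is an integer, the shift by $T$ multiplies the Fourier transform at all points $\xi-m$ by the same factor $e(-T\xi)$. The proposition now follows from~\eqref{eqn:exact} and $Z=(1+O(\delta))TB$.
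\end{proof}

We finally deduce Theorem~\ref{thm:seed}. Take $v$ from Proposition~\ref{pro:function}, with $\delta$ a sufficiently small multiple of $2^{-k}$. Squaring the estimate in the proposition, averaging over the signs, and integrating over $0\le\xi\le1$ gives $\int v^2=(1+O(\delta))Z$.

Let $n\equiv5\pmod{24}$ be a large prime, and put $M=nZ$ and $K=\lceil2\log_2n\rceil$. Then~(i) holds. First take $u_t=v(t/n)$. Then $M^{-1}\sum_tu_t^2$ tends to $1+O(\delta)$ as $n\to\infty$, and Poisson summation gives
\[
U(x-m/n)=\frac1{\sqrt Z}\sum_{m'\equiv m\ (\mathrm{mod}\ n)}\widehat v(m'-nx).
\]
Hence the sum in~(iii) has modulus $1+O(\delta)$, and the sum in~(iv) is at most
\[
\frac\pi{n\sqrt Z}\sum_{m'\in\Z}\abs{m'-nx}\,\abs{\widehat v(m'-nx)}=O_v(1/n).
\]
Now round each $u_t$ towards zero to a multiple of $2^{1-K}$. This changes $M^{-1}\sum_tu_t^2$ and the sums in~(iii) and~(iv) by $O(n\sqrt Z\,2^{-K})=O_v(1/n)$. For large $n$, we obtain a $k$-seed. This completes the proof of Theorem~\ref{thm:seed}, and with it that of Theorem~\ref{thm:main}.

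\end{document}
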